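\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\jx}{\langle\mathbf{x}\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Black holes with a rotating fluid envelope]{Existence of black hole solutions to the Einstein-Euler equations with a rotating fluid envelope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Black holes surrounded by a self-gravitating perfect fluid have been studied formally and numerically since the 1970s. We prove that they exist, for every subextremal spin and with arbitrarily heavy fluid. We also prove that a perfect fluid can hold any number of nondegenerate black holes in stationary equilibrium, in an asymptotically flat spacetime without struts.
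\end{abstract}

\maketitle

\section{Introduction}

In geometric units, a relativistic perfect fluid with energy density $\mu$, pressure $p$ and four-velocity $\mathbf{w}$ obeys the Einstein-Euler equations
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12Rg=8\pi\big((\mu+p)\,\mathbf{w}\otimes\mathbf{w}+pg\big).
\end{equation}
For a stationary axisymmetric fluid in circular motion one uses cylindrical coordinates $(r,\varphi,z)$ and writes
\begin{equation}\label{metric}
\begin{gathered}
g=-e^{-2u}dt^2+X(d\varphi-\omega\,dt)^2+A^2(dr^2+dz^2),\\
X=W^2e^{2u},\qquad A=e^{u+k}|\nabla W|,\qquad
\mathbf{w}=\frac{e^u(\partial_t+\omega\partial_\varphi)+vX^{-1/2}\partial_\varphi}{\sqrt{1-v^2}} .
\end{gathered}
\end{equation}
The unknowns are functions on the half plane $\Pi=\{(r,z):r>0\}$. The Euler equation becomes
\begin{equation}\label{euler}
dp=(\mu+p)\,\Theta_v,\qquad
\Theta_v=\frac{(1+v^2)\,du+v^2\,dW/W-vWe^{2u}\,d\omega}{1-v^2}.
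\end{equation}
A nondegenerate horizon appears in these coordinates as a segment of the axis, called a rod. On the rest of the axis one needs $k=0$. Otherwise $g$ has a conical singularity there, called a strut.

Slowly rotating solutions without horizons were constructed by Heilig \cite{He} and Makino \cite{Ma}. The boundary value problem for a black hole surrounded by fluid was formulated by Bardeen \cite{Ba}. It has been treated with the gravity of the fluid neglected \cite{FM,AJS}, by formal expansion \cite{Wi}, and numerically \cite{NE,AP}. To our knowledge it has no existence theorem. The closest rigorous results concern other matter of small amplitude around one Kerr black hole: Chodosh and Shlapentokh-Rothman \cite{CS} treat a Klein-Gordon field, and Jabiri \cite{Ja} treats collisionless matter.

An older question is whether several black holes can stay at rest without struts. In vacuum this is impossible for static nondegenerate holes \cite{BM} and for two rotating holes \cite{NH,CENS}. The Majumdar-Papapetrou solutions achieve it with extremal charge, and their horizons are degenerate \cite{HH}. An external field can remove the struts at the expense of asymptotic flatness \cite{AV}. Pairs of holes balanced by a scalar field were found numerically by Herdeiro and Radu \cite{HR}. We know of no proof that matter satisfying the dominant energy condition can balance nondegenerate holes in an asymptotically flat four-dimensional spacetime. This paper answers both existence questions.

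Our starting point is Wu's treatment \cite{Wu} of Newtonian planets with a solid core, which builds on Auchmuty and Beals \cite{AB} and Li \cite{Li}. There the core acts on the gas through a given potential $\Phi$, and the density solves
\begin{equation}\label{newton}
G(\rho)=B\rho+\Phi+J(r)+\lambda\quad\text{where }\rho>0,\qquad B\rho=\rho*\frac1{|\x|}.
\end{equation}
Here $G$ is the enthalpy, $J$ is the centrifugal potential and $\lambda$ is a constant. The problem is first solved in a bounded region. The key observation in the heavy core argument of \cite{Wu} is that the potential of the core, evaluated at a point of low density, bounds $\lambda$ from above. This bound keeps the gas away from the artificial boundary, which can then be discarded. We let a black hole play the part of the core.

Two things change. First, we use a fixed point argument in place of minimization. Wu's bound on $\lambda$ survives because it does not use minimality. Second, a black hole is deformed by the fluid, so its potential is not given. We control the deformation through the harmonic map form of the vacuum equations, following Weinstein \cite{We}. The maximum principle for such maps gives estimates that stay uniform when the hole is much smaller than the fluid body. This uniformity lets us treat heavy fluids and several holes.

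With several holes the force on each must vanish, although the fluid touches none of them. We place the holes in the thin hollow vortex along the axis of a large star. A dense ring just above each hole pulls it upward. The ring hangs from a column of reduced pressure in the wall of the vortex, and the column is held up by buoyancy.

\section{Statement of Results}

By a \emph{regular solution with $N$ black holes} we mean a solution of \eqref{EE} of the form \eqref{metric}, defined for $t\in\R$ and $\x\in\R^3$ outside $N$ disjoint rods, with the following properties.
\begin{enumerate}
\item The functions $\mu,p\ge0$ are continuous, with compact support disjoint from the axis. The metric is $C^2$, and it is smooth outside this support. In particular there are no struts.
\item In Cartesian coordinates $g$ differs from the Minkowski metric by $O(|\x|^{-1})$, and each derivative decays one power faster.
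\item At each rod, $g$ extends smoothly across a bifurcate Killing horizon with spherical cross sections.
\end{enumerate}
The angular momentum of a hole is its Komar integral. We write
\[
\cA(M,a)=8\pi M\big(M+\sqrt{M^2-a^2}\big)
\]
for the horizon area of the Kerr metric.

A \emph{rotation law} is a pair of smooth functions $\cH$ and $v\in(-1,1)$, defined on an open set of values $(u,W,\omega)$, such that $d\cH=\Theta_v$. By differentiation one checks that uniform rotation,
\[
v=We^{2u}(\Omega-\omega),\qquad \cH=u-\tfrac12\log(1-v^2),
\]
is a rotation law. So is rotation with constant specific angular momentum $l$,
\begin{equation}\label{constl}
v=\frac{l}{We^{2u}(1-l\omega)},\qquad \cH=u+\log(1-l\omega)+\tfrac12\log(1-v^2).
\end{equation}
A barotropic equation of state is written in terms of the logarithmic enthalpy $h$ as $p=P(h)$, $\mu+p=P'(h)$. We assume
\begin{equation}\label{eos}
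P\in C^{1,\alpha}_{\rm loc}(\R)\text{ for some }\alpha>0,\quad P=0\text{ for }h\le0,\quad P'>P\text{ for }h>0.
\end{equation}
Then \eqref{euler} holds whenever $h-\cH$ is constant. The main examples are the polytropes with rest mass density $\rho$,
\begin{equation}\label{poly}
p=K\rho^\gamma,\qquad \mu=\rho+\frac{p}{\gamma-1},\qquad e^h=1+\frac{K\gamma}{\gamma-1}\rho^{\gamma-1},\qquad\gamma>1 .
\end{equation}

\begin{theorem}\label{thm1}
Let $|a|<M$. Let $\cH_0$ be the function $\cH$ of a rotation law, evaluated on the Kerr metric $(M,a)$ in Weyl coordinates. Suppose that $\cH_0$ is defined on a compact set $S\subset\Pi$ and that
\[
0<h_*<\max_S\cH_0-\max_{\partial S}\cH_0 .
\]
Then there is $\eps_1>0$ with the following property. If $P$ satisfies \eqref{eos}, $0<h_c\le h_*$, and $\eps':=\max_{[0,h_c]}P'<\eps_1$, there is a regular solution with one black hole such that
\begin{enumerate}
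\item the fluid is supported in $S$, obeys the given rotation law and equation of state, and has $\max h=h_c$;
\item the hole has angular momentum $Ma$ and area $\cA(M,a)(1+O(\eps'))$.
\end{enumerate}
\end{theorem}

A stable circular orbit of Kerr is a strict local maximum of $\cH_0$ for the law \eqref{constl} with the angular momentum of that orbit. So Theorem \ref{thm1} gives slender tori of any fixed polytrope around every such orbit. For large $K$ it gives self-gravitating versions of the thick tori of \cite{FM,AJS}. These tori are light. The next theorem removes the restriction on the mass.

\begin{theorem}\label{thm2}
Let $|a|<M$, $m>0$, $\ell>0$ and $\gamma>4/3$. For every sufficiently large $K$ there is a regular solution with one black hole such that
\begin{enumerate}
\item the fluid obeys \eqref{poly}, and \eqref{constl} with $l=\ell K^{1/(6\gamma-8)}$;
\item the fluid has total rest mass $m$;
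\item the hole has angular momentum $Ma$ and area $\cA(M,a)(1+O(K^{-1/(3\gamma-4)}))$.
\end{enumerate}
\end{theorem}

Our last result concerns several holes.

\begin{theorem}\label{thm3}
Let $N\ge1$, $|a_i|<M_i$ for $i=1,\dots,N$, and $\vartheta\in(0,1)$. There is a regular solution with $N$ black holes such that
\begin{enumerate}
\item $0\le p\le\vartheta\mu$ everywhere;
\item the $i$th hole has angular momentum $M_ia_i$, and its area differs from $\cA(M_i,a_i)$ by less than $\vartheta$.
\end{enumerate}
\end{theorem}

The fluid in Theorem \ref{thm3} is much heavier than the holes, and it is not barotropic. It can be read as an ideal gas with variable entropy: the first two relations in \eqref{poly} define $\rho$ and $K$ pointwise, and a circular flow conserves both. We make no claim about uniqueness, stability or degenerate horizons.

Section \ref{s3} solves the field equations for a given source. Theorems \ref{thm1}, \ref{thm2} and \ref{thm3} are then proved in Sections \ref{s4}, \ref{s5} and \ref{s6}.

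\section{Fixed Point Formulation}\label{s3}

Let $\nabla$ and $\Delta_2$ be the gradient and Laplacian of the $(r,z)$ plane. Put
\[
\Delta_Wf=W^{-1}\nabla\cdot(W\nabla f),\quad *df=f_r\,dz-f_z\,dr,\quad \partial=\tfrac12(\partial_z-i\partial_r),\quad\jx=1+|\x| .
\]
Functions on $\Pi$ are identified with axisymmetric functions on $\R^3$, or on $\R^n$ when $r$ is read as the radius in $\R^{n-1}$. The components of \eqref{EE} for the Ricci tensor along $\partial_t,\partial_\varphi$ are (see \cite{BW,Ba})
\begin{equation}\label{field}
\Delta_2W=s_1,\quad \Delta_Wu+\tfrac12W^2e^{4u}|\nabla\omega|^2=-4\pi s_2,\quad \nabla\cdot(W^3e^{4u}\nabla\omega)=-s_3,
\end{equation}
where $s=(s_1,s_2,s_3)$ must equal the \emph{fluid source} $s'$, given by
\begin{equation}\label{source}
\begin{gathered}
s_1'=16\pi A^2Wp,\qquad s_2'=A^2\Big((\mu+p)\frac{1+v^2}{1-v^2}+2p\Big),\\
s_3'=16\pi A^2X(\mu+p)\frac{v}{1-v^2}.
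\end{gathered}
\end{equation}
The trace-free part of the $(r,z)$ components is $dk=\eta$, where
\begin{equation}\label{eta}
\begin{gathered}
\eta=2\,\mathrm{Re}\Big[\Big(\frac{Q}{\partial W}-\frac{s_1}{8\,\bar\partial W}\Big)(dz+i\,dr)\Big],\\
Q=W(\partial u)^2-\tfrac14W^3e^{4u}(\partial\omega)^2 .
\end{gathered}
\end{equation}

We first regard $s$ as given. Fix a compact set $S\subset\Pi$ and a closed disc $D\subset\Pi$ containing $S$ in its interior. Fix distinct points $\x_i=(0,0,z_i)$, pairs $|a_i|<M_i$, and a constant $C_0$. We assume that $s$ vanishes outside $S$ and that $\|s\|_\infty\le C_0\eps$, with $\eps$ small. There are two regimes.
\begin{itemize}
\item[(F)] $N=1$, $z_1=0$, and the hole has Kerr parameters $(M_1,a_1)$.
\item[(N)] $N\ge1$, and the $i$th hole has Kerr parameters $(\eps M_i,\eps a_i)$.
\end{itemize}
Constants in this section depend on the fixed data but not on $s$ or $\eps$. Continuity in $s$ refers to the weak-$*$ topology.

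The first equation in \eqref{field} says that $W/r$ has Laplacian $s_1/r$ in $\R^4$. We take the solution tending to $1$ at infinity. Then $\nabla^j(W/r-1)=O(\eps\jx^{-2-j})$ for $j\le1$, and for all $j$ away from $S$. On a fixed strip along the axis, disjoint from $D$, the function $W$ is harmonic. There we choose $Z$ so that $Z+iW$ is holomorphic in $z+ir$ and $Z(0,0)=0$. Thus $Z=z+O(\eps)$.

Similarly, let $\omega_1$ be the decaying solution of $\nabla\cdot(r^3\nabla\omega_1)=-s_3$, a Poisson equation in $\R^5$. The form $\beta=r^3*d\omega_1$ satisfies
\begin{equation}\label{beta}
|\beta|\le C\|s_3\|_\infty r^3\jx^{-4},\qquad\nabla\cdot(r^{-3}\beta)=0 .
\end{equation}
The third equation in \eqref{field} says that $\theta:=W^3e^{4u}*d\omega$ equals $dY+\beta$ for some function $Y$. We view $\Psi=(X,Y)$ as a map into the hyperbolic plane with metric $X^{-2}(dX^2+dY^2)$ and distance $\dd$. The last two equations in \eqref{field} are then equivalent to
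\begin{equation}\label{tau}
\tau(\Psi):=\Big(\Delta_W\log X+\frac{|\theta|^2}{X^2},\ \frac XW\nabla\cdot\frac{W\theta}{X^2}\Big)=\Big(\frac{2s_1}W-8\pi s_2,\ 0\Big).
\end{equation}
When $\beta=0$, $\tau$ is the tension field in the frame $X\partial_X,X\partial_Y$.

Let $\Psi_i=(W^2e^{2u_i},Y_i)$ be the harmonic map of the $i$th Kerr metric, as a function of its Weyl coordinates $(W,Z)$, centered at $Z=z_i$. Let $J_i$ be its angular momentum. Its horizon is a rod $\{W=0,\ |Z-z_i|\le\kappa_i\}$. At an end $Z_*$ of a rod we use coordinates $x,y\ge0$ defined by
\begin{equation}\label{pole}
\pm(Z-Z_*)+iW=\tfrac12(x+iy)^2 .
\end{equation}
The sign is chosen so that the rod lies in $x=0$ and the adjacent axis in $y=0$. These coordinates are used near the rod with its other end removed. The explicit Kerr metric has the following properties.
\begin{itemize}
\item $u_i>0$ and $|d\Psi_i|\le C/W$.
\item Off the rod, $u_i$ is smooth in $(W^2,Z)$. So is $(Y_i\pm4J_i)/W^4$ near the axis above and below the rod, respectively.
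\item At infinity $u_i$ is asymptotic to the mass divided by $|\x|$, and $Y_i$ is bounded. Each derivative gains one power of decay.
\item In the coordinates \eqref{pole}, $\log(W^2e^{2u_i}/y^2)$ and $(Y_i\pm4J_i)/y^4$ are smooth in $(x^2,y^2)$.
\end{itemize}

\begin{lemma}\label{model}
There is a map $\Psi_0=(X_0,Y_0)$, equal near each rod to $\Psi_i(W,Z)$ up to a constant added to $Y$, such that
\[
X_0\ge W^2,\qquad|d\Psi_0|\le C/r,\qquad|\tau(\Psi_0)|\le C\eps\jx^{-4}.
\]
\end{lemma}

\begin{proof}
By \eqref{beta} and the first two bounds, the terms of $\tau(\Psi_0)$ that contain $\beta$ are $O(\eps\jx^{-4})$. So we may ignore $\beta$.

In regime (F), let $\chi$ be a smooth cutoff, even in $z$, compactly supported in the strip and equal to $1$ near the rod. Put $\tilde Z=z+\chi(Z-z)$ and $\Psi_0=\Psi_1(W,\tilde Z)$. Since $\Psi_1$ is harmonic, the tension of $\Psi_0$ is
\begin{multline*}
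(|\nabla\tilde Z|^2-|\nabla W|^2)\nabla_Z\partial_Z\Psi_1+2(\nabla W\cdot\nabla\tilde Z)\nabla_W\partial_Z\Psi_1\\
+(\Delta_W\tilde Z)\,\partial_Z\Psi_1+s_1\partial_W\Psi_1 .
\end{multline*}
It vanishes near the rod. Elsewhere $|\partial_Z\Psi_1|\le C\jx^{-2}$ and $|\nabla\partial_Z\Psi_1|\le C\jx^{-3}$. The first two coefficients are $O(\eps\jx^{-2})$ and the third is $O(\eps\jx^{-3})$. This gives the bound.

In regime (N), take cutoffs $\chi_i$ equal to $1$ near $\x_i$ and supported in fixed disjoint balls in the strip. Let $\hat Y_i$ be $4J_i$ times a fixed smooth function of $(z-z_i)/|\x-\x_i|$ that equals $\mp1$ near $\pm1$. Put
\[
X_0=W^2\exp\Big(2\sum\chi_iu_i\Big),\qquad Y_0=\sum\big(\chi_iY_i+(1-\chi_i)\hat Y_i\big).
\]
The tension vanishes on fixed neighborhoods of the points $\x_i$. Outside them, by scaling, $u_i$ is $O(\eps)$ and $Y_i,\hat Y_i$ are $O(\eps^2)$, with all derivatives. Near the axis, $Y_0$ is a constant plus $W^4$ times a smooth function of size $\eps^2$. At infinity only the $\hat Y_i$ contribute, and they give $O(\eps^2\jx^{-4})$.
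\end{proof}

\begin{lemma}\label{solve}
For small $\eps$, equation \eqref{tau} has exactly one solution with second derivatives in $L^q_{\rm loc}(\Pi)$ for all $q<\infty$ and with $\dd(\Psi,\Psi_0)=O(\jx^{-1})$. It satisfies
\begin{equation}\label{est}
\dd(\Psi,\Psi_0)+r|\nabla\log(X/X_0)|+r|\nabla(Y-Y_0)|/X\le C\eps\jx^{-1},
\end{equation}
and it depends continuously on $s$ in $C^1_{\rm loc}(\Pi)$.
\end{lemma}

\begin{proof}
For any two maps, $\dd=\dd(\Psi,\Psi')$ satisfies weakly
\begin{equation}\label{comp}
\Delta_W\dd\ge-|\tau(\Psi)-\tau(\Psi')|-|\tau(\Psi')|\,\dd .
\end{equation}
For $\beta=0$ this follows from the convexity of the distance, as in \cite{We}. The last term appears because our frame turns by an angle at most $\dd$ along a geodesic of length $\dd$. In general, neither $\dd$ nor $\tau$ changes if we add the same function to $Y$ and $Y'$ and subtract its differential from $\beta$. In this way $\beta$ and its divergence can be made zero at any given point, which gives \eqref{comp}.

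Up to the factor $W/r$, $\Delta_W$ is a uniformly elliptic operator in divergence form on $\R^3$. Its Green function is therefore comparable to that of the Laplacian \cite{LSW}. The axis has zero capacity. Hence a bounded function $\dd\ge0$ that tends to zero at infinity satisfies
\begin{equation}\label{mp}
\Delta_W\dd\ge-c\jx^{-4}\ \text{ off the axis}\quad\Longrightarrow\quad\dd\le Cc\jx^{-1}.
\end{equation}
The same holds on a subdomain if $\dd$ vanishes on its boundary. When $|\tau(\Psi')|\le C\eps\jx^{-4}$, the last term of \eqref{comp} can be absorbed in \eqref{mp}. This proves uniqueness.

We also need a gradient estimate. For small $\vartheta$, in the unit ball,
\begin{equation}\label{grad}
|w|\le\vartheta,\quad|\Delta w|\le C(|\nabla w|^2+|\nabla w|+\vartheta)\quad\Longrightarrow\quad(1-|\x|)|\nabla w|\le C'\vartheta .
\end{equation}
Indeed, let $n$ be the maximum of $(1-|\x|)|\nabla w|$. The interior estimate for the Poisson equation gives $n\le C\vartheta/t+Ct(n^2+n+\vartheta)$ for $t\le1/2$, and we take $t=c/(1+n)$. The same argument works at a smooth boundary where $w=0$.

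Now exhaust $\Pi$ by discs $D_n$. On $D_n$ consider, for $0\le t\le1$,
\[
\tau(\Psi)=t(2s_1/W-8\pi s_2,0)+(1-t)\tau(\Psi_0),\qquad\Psi=\Psi_0\text{ on }\partial D_n .
\]
By \eqref{comp} and \eqref{mp}, every solution has $\dd(\Psi,\Psi_0)\le C\eps\jx^{-1}$. Around a point $(r_0,z_0)$, rescale the disc of radius $r_0/2$ to unit size. Move $\Psi_0(r_0,z_0)$ to $(1,0)$ by a dilation and a translation of the target. Lemma \ref{model} then puts $w=\Psi-\Psi_0$ in the situation of \eqref{grad}, and the rescaled boundary of $D_n$ has bounded curvature. This gives \eqref{est}, and hence $L^q$ bounds on second derivatives.

So the set of $t$ for which a solution exists is closed. It contains $0$. It is also open, because the linearized operator has index zero and is injective by the infinitesimal form of \eqref{comp}. Take $t=1$ and let $n\to\infty$ to obtain $\Psi$. Continuity in $s$ follows from these bounds and uniqueness.
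\end{proof}

We recover $\omega$ from $\theta$. Along horizontal rays \eqref{est} gives $|\nabla\omega|=O(|\x|^{-3})$, so we can require $\omega\to0$ along them.

\begin{lemma}\label{axis}
\begin{enumerate}
\item Near the axis and off the rods, $u$ and $\omega$ are smooth on $\R^3$, and $\eta$ is the differential of $r^2$ times a smooth function. At a fixed distance from the rods, $|\nabla u|+|\theta|/X$ is at most $C$ in regime {\rm(F)} and at most $C\eps$ in regime {\rm(N)}.
\item At infinity $u=O(|\x|^{-1})$ and $\omega=O(|\x|^{-3})$, and each derivative gains one power.
\item In the coordinates \eqref{pole}, $f=\log(X/y^2)$ and $(\omega-\Omega_i)/x^2$ are smooth even functions of $x$ and of $y$, for some constant $\Omega_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near the axis $\beta$ is closed. By \eqref{beta} we can absorb it into $Y$ without losing \eqref{est}. Then $\Psi$ is a harmonic map of the flat $\R^3$ with cylindrical coordinates $(W,Z)$.

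Near an interior point of a rod, $\Psi$ has bounded range. For a fixed point $o$ of the target, $\Delta\cosh\dd(\Psi,o)\ge|d\Psi|^2$. A bounded subharmonic function extends across a line, so $\Psi$ has finite energy and is weakly harmonic across the rod. A weakly harmonic map into the hyperbolic plane with bounded range is smooth \cite{HKW}.

The remaining points are treated together. At an axis point off the rods, put $(x,y)=(Z,W)$ and $n=1$. At an end of a rod, use \eqref{pole} and put $n=2$; in regime (N), first rescale the hole to unit size. In both cases $\Psi$ is harmonic on a domain in $\R^n\times\R^2$ minus $\{y=0\}$, where $y$ is the radius in $\R^2$. Write $X=y^2e^f$, and subtract from $Y$ its value on the axis. Then $f$ and $Y/y^2$ are bounded. By \eqref{grad} on balls of radius $y/2$, we have $y|\nabla f|\le C\eps+Cy$. The equations are
\[
\Delta f=-e^{-2f}y^{-4}|\nabla Y|^2,\qquad LY:=\Delta_xY+Y_{yy}-\frac3yY_y-2\nabla f\cdot\nabla Y=0 .
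\]
For small $y$ and $\eps$, the function $b=y^{7/2}+y^2|x-x_0|^2$ satisfies
\[
Lb\le-y^{3/2}-3|x-x_0|^2+Cy^2<0 .
\]
On the boundary of a small cylinder $\{|x-x_0|<y_0,\ 0<y<y_0\}$ we have $|Y|\le Cb$, and hence the same holds inside. As $x_0$ is arbitrary, $|Y|\le Cy^{7/2}$. Interior estimates give $|\nabla Y|\le Cy^{5/2}$.

So $\Delta f$ is bounded, and $f\in C^{1,\alpha}$ for all $\alpha<1$. It follows that $f_y/y\in L^q$ for all $q<\infty$. The function $w=Y/y^4$ is locally in $H^1(\R^n\times\R^6)$, and there it solves
\[
\Delta w=2\nabla f\cdot\nabla w+8wf_y/y .
\]
Thus $w\in C^{1,\alpha}$. Schauder estimates, applied in turn to $f$ and $w$, show that both are smooth. Up to a common sign,
\[
\omega_x=\frac Wy\,e^{-2f}(4w+yw_y),\qquad\omega_y=-We^{-2f}w_x .
\]
Since $W=y$ or $W=xy$, this proves (3) and the smoothness in (1). The statement on $\eta$ follows from \eqref{eta}.

For $n=1$, if $f$ and $Y/y^2$ are $O(\vartheta)$ on a ball of fixed size, the argument bounds all derivatives of $f$ and $w$ by $O(\vartheta)$. This gives the bounds in (1). Applied at scale $|\x|$, with $\vartheta=|\x|^{-1}$, it gives the decay of $u$ and $\omega=O(|\x|^{-2})$. Finally, the last equation in \eqref{field} is uniformly elliptic in divergence form near infinity in $\R^5$. Comparison with its Green function gives $\omega=O(|\x|^{-3})$.
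\end{proof}

For a general source, $\eta$ is not closed. We define $k$ on $D$ as the minimizer of $\|dk-\eta\|_{L^2(D)}$. Its additive constant is fixed by requiring that, at one point of $\partial D$, $k$ equal the integral of $\eta$ along a fixed path outside $D$ that starts on the axis above all rods. The $L^4$ estimate for the Neumann problem bounds $k$ in $C^{1/2}(D)$. Thus $s$ determines the metric on $D$.

Fix disjoint arcs $\Gamma_i$ in the strip, each running around one rod from the axis below it to the axis above it. Put
\[
F_i=\int_{\Gamma_i}\eta .
\]
By Lemmas \ref{solve} and \ref{axis}, the functions $W,u,\omega\in C^1(D)$ and $k\in C(D)$, and the numbers $F_i$, depend continuously on $s$. In regime (F), $W,u,\omega$ are within $O(\eps)$ of their Kerr values on $D$, and $|k|\le C$. In regime (N), $W-r$, $u$ and $\omega$ are $O(\eps)$ in $C^{1,1/2}(D)$, and $A-1$ is $O(\eps)$ in $C^{1/2}(D)$.

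\begin{lemma}\label{limit}
In regime {\rm(N)}, suppose $s_2=\eps\sigma$ and $|s_1|,|s_3|\le\eps^{5/4}$. Let $\Phi_i=M_i/|\x-\x_i|$ and $U=B\sigma+\sum\Phi_i$. Let $\cH$ be given by \eqref{constl} with $l=\sqrt\eps\,\ell$ and $\ell$ fixed. Then, as $\eps\to0$ and uniformly in $s$,
\begin{gather*}
u/\eps-U\to0,\qquad\cH/\eps-\Big(U-\frac{\ell^2}{2r^2}\Big)\to0\qquad\text{in }C^1(D),\\
F_i/\eps^2+4M_i\,\partial_z(U-\Phi_i)(\x_i)\to0 .
\end{gather*}
If $s/\eps$ stays bounded in $C^\alpha(\Pi)$ for some $\alpha>0$, the first two limits hold in $C^2(D)$.
\end{lemma}

\begin{proof}
It suffices to treat a sequence $\eps\to0$ along which $\sigma$ converges weak-$*$. We define $U$ by the limiting $\sigma$. By \eqref{est}, a subsequence of $(u/\eps,Y/\eps)$ converges in $C^1_{\rm loc}(\Pi)$ to some $(\hat U,\hat Y)$. The difference $\hat U-U$ is harmonic off the axis and is $O(\jx^{-1})$, so it vanishes. The function $w=\hat Y/r^2$ is $O(\jx^{-1})$ and solves $\Delta w=4w/r^2$ in $\R^3$ off the axis. So $|w|$ is subharmonic, and $w=0$. The limit of $\cH/\eps$ follows because $\omega=O(\eps)$. The $C^2$ statement follows from Schauder estimates for \eqref{field}.

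By Lemma \ref{axis}(1) and dominated convergence,
\[
F_i/\eps^2\to\int_{\Gamma_i}r(U_r^2-U_z^2)\,dr+2rU_rU_z\,dz .
\]
This form is closed where $U$ is harmonic, and it vanishes on the axis. So we may shrink $\Gamma_i$ to $\x_i$. The terms quadratic in $\Phi_i$ integrate to zero by symmetry. The cross terms tend to $2\partial_z(U-\Phi_i)(\x_i)\int_{\Gamma_i}r*d\Phi_i$, and the last integral is $-2M_i$.
\end{proof}

The next proposition reduces \eqref{EE} to the equation $s=s'$. Recovering the omitted field equations from the Euler equation is a familiar step; compare \cite{AKR}. The extra term $\psi$ is needed only in Section \ref{s6}.

\begin{prop}\label{fixed}
Let $\mu,v$ be H\"older continuous and $p\in C^{1,\alpha}$ on $S$, with $|v|<1$ and with $\mu,p\ge0$ vanishing near $\partial S$. Suppose that they satisfy \eqref{euler} for the metric determined by $s$, and that $s=s'+(0,\psi,0)$ with $\psi$ smooth. Then for small $\eps$,
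\begin{gather}
d\eta=|\nabla W|^{-2}\,dW\wedge\big(s_1(dk-\eta)-8\pi W\psi\,du\big),\label{bianchi}\\
\|dk-\eta\|_{L^2(D)}\le C\|\psi\,du\|_{L^2(D)},\qquad\int_\Pi d\eta=-\sum F_i .\label{stokes}
\end{gather}
If $\psi=0$ and $F_i=0$ for all $i<N$, we obtain a regular solution with $N$ black holes. The $i$th hole has angular momentum $J_i$, and its area is $1+O(\eps)$ times that of the $i$th Kerr metric.
\end{prop}

\begin{proof}
By \eqref{source}, $s_1$ has first derivatives in $L^4$, and hence so does $\eta$. From \eqref{field},
\begin{equation}\label{dbarQ}
\bar\partial Q=-2\pi Ws_2\,\partial u+\tfrac18s_3\,\partial\omega-\big(|\partial u|^2-\tfrac34W^2e^{4u}|\partial\omega|^2\big)\partial W .
\end{equation}
Also $2\partial\log|\nabla W|=\partial^2W/\partial W+s_1/(4\bar\partial W)$. Differentiating \eqref{eta} with these two identities gives
\[
d\eta=\frac{dW\wedge\Xi}{2|\nabla W|^2},\qquad\Xi=ds_1-2s_1(\eta+d\log|\nabla W|)-16\pi Ws_2\,du+s_3\,d\omega .
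\]
Now insert \eqref{source}. Modulo multiples of $dW$,
\[
\Xi=2s_1(dk-\eta)-16\pi W\psi\,du+16\pi A^2W\big(dp-(\mu+p)\Theta_v\big).
\]
This proves \eqref{bianchi}.

By the definition of $k$, we have $\eta-dk=*d\phi$ with $\phi\in H^1_0(D)$. Hence $\|dk-\eta\|_2\le C\|d\eta\|_2$. Since $s_1=O(\eps)$, the first part of \eqref{stokes} follows. The second part is Stokes' theorem, since $\eta$ vanishes on the axis off the rods and is $O(|\x|^{-3})$.

Let $\psi=0$. Then $\eta$ is closed, and $k$ extends to a primitive of $\eta$ on $\Pi$ that vanishes on the top part of the axis. By \eqref{stokes}, all the $F_i$ vanish. So $k=0$ on every part of the axis. By Lemma \ref{axis}, $g$ is smooth there and asymptotically flat. Schauder estimates for \eqref{field}, together with $dk=\eta$, show that $g$ is $C^2$, and smooth outside the fluid.

Only the trace of the $(r,z)$ components of the Ricci equation remains. So the two sides of \eqref{EE} differ by a function $E$ times the $(t,\varphi)$ block of $g$. Both sides are divergence free, by the Bianchi identity and \eqref{euler}. This gives $E\,dW=0$, so $E=0$.

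It remains to examine the rods. In the coordinates \eqref{pole},
\[
g=-x^2e^{-f}dt^2+y^2e^f(d\varphi-\omega\,dt)^2+e^{f+2\til k}(dx^2+dy^2),
\]
where $\til k=k+\frac12\log(1+y^2/x^2)$. With $\partial=\frac12(\partial_x-i\partial_y)$, equations \eqref{eta} and \eqref{dbarQ} become
\begin{align*}
i(x+iy)\,\partial\til k&=y\,\partial f-\tfrac12xy(\partial f)^2+\tfrac12x^{-1}y^3e^{2f}(\partial\omega)^2,\\
\Delta_2\til k&=f_x/x-\tfrac14|\nabla f|^2+\tfrac34x^{-2}y^2e^{2f}|\nabla\omega|^2 .
\end{align*}
The right sides are smooth by Lemma \ref{axis}(3). The first equation shows that $\til k$ extends evenly in $x$ and $y$, is smooth away from the origin, and has bounded gradient. The second shows that it is smooth at the origin too.

We have $\til k=0$ on $y=0$. By the first equation, $f+\til k$ is constant on $x=0$, equal to $f_*=f(0,0)$. Put $\varkappa=e^{-f_*}$, and use the coordinates $xe^{\pm\varkappa t}$ and $ye^{i(\varphi-\Omega_it)}$. In them $x^2$, $x^2dt$ and $dx^2-\varkappa^2x^2dt^2$ are smooth, and therefore so is $g$. The charts from the two ends of the rod cover a bifurcate Killing horizon with spherical cross sections and surface gravity $\varkappa$.

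Its area is $2\pi\int ye^{f+\til k}dy=4\pi\kappa_ie^{f_*}$. The same formula holds for Kerr, and by \eqref{est} the two values of $f_*$ differ by $O(\eps)$. The Komar angular momentum is $-\frac18\int_{\Gamma_i}\theta=J_i$.
\end{proof}

\section{Existence for Light Tori with Fixed Black Hole}\label{s4}

Here the field of the hole dominates that of the fluid, and it confines the fluid by itself. We use the Schauder-Tychonoff theorem, recalling that bounded, weak-$*$ closed subsets of $L^\infty$ are compact.

\begin{proof}[Proof of Theorem \ref{thm1}]
Work in regime (F) with $C_0=1$. Given $s$ supported in $S$ with $\|s\|_\infty\le\eps$, evaluate $\cH$ and $v$ on the metric determined by $s$. On $S$ put
\[
h=\cH-\max_S\cH+h_c,\qquad p=P(h),\qquad\mu=P'(h)-P(h).
\]
Since $\cH=\cH_0+O(\eps)$ and $h_c\le h_*$, there is $\eps_0>0$ such that $h<0$ on $\partial S$ for $\eps\le\eps_0$. So $\mu$ and $p$, extended by zero, satisfy \eqref{euler} everywhere. Their source obeys $\|s'\|_\infty\le C_1\eps'$, and neither $\eps_0$ nor $C_1$ depends on $P$ or $h_c$.

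Decrease $\eps_0$ so that Section \ref{s3} applies, and take $\eps_1=\eps_0/C_1$ and $\eps=C_1\eps'$. Then $s\mapsto s'$ maps the ball $\|s\|_\infty\le\eps$ continuously into itself, and so has a fixed point. Since $N=1$, Proposition \ref{fixed} completes the proof.
\end{proof}

\section{Existence for Heavy Tori with Prescribed Mass}\label{s5}

We work in regime (N), with one hole $(\eps M,\eps a)$ at the origin. We seek a fluid with rest mass density $\eps\rho$, pressure $\eps^2\rho^\gamma$, rest mass $\eps m$, and $l=\sqrt\eps\,\ell$. The limiting equation is \eqref{newton} with
\[
G(\rho)=\frac{\gamma}{\gamma-1}\rho^{\gamma-1},\qquad\Phi=\frac M{|\x|},\qquad J=-\frac{\ell^2}{2r^2}.
\]
Note that $\Phi+J\le M^2/(2\ell^2)$. Recall the elementary inequality
\begin{equation}\label{interp}
\|B\rho\|_\infty\le c_0\|\rho\|_1^{2/3}\|\rho\|_\infty^{1/3}.
\end{equation}
As $\gamma-1>1/3$, we can fix $L$ so that
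\begin{equation}\label{L}
G(L)>c_0(2m)^{2/3}L^{1/3}+\frac{M^2}{2\ell^2}+1 .
\end{equation}
Let $\mathcal C$ be the set of axisymmetric $\rho$ that are even in $z$ and nonincreasing in $|z|$, with $0\le\rho\le L$ and $\int\rho\,d\x\le2m$.

\begin{lemma}\label{decay}
$B\rho(\x)\to0$ as $|\x|\to\infty$, uniformly for $\rho\in\mathcal C$.
\end{lemma}

\begin{proof}
Fix $b>0$, and consider the ball of radius $b$ around a distant point $\x$. By rotating it about the axis, or moving it toward $z=0$, we obtain at least $c|\x|/b$ disjoint balls that each carry at least as much mass. So its mass is at most $Cmb/|\x|$. By \eqref{interp}, $B\rho(\x)\le C(b/|\x|)^{2/3}+2m/b$.
\end{proof}

Let $E=\{R_0\le r\le2R_0,\ |z|\le R_0\}$, with volume $|E|$, and let $e_1=M/(9R_0)$. Since $\gamma>4/3$, we can fix $R_0$ so large that
\begin{equation}\label{E}
\Phi+J\ge3e_1\ \text{ on }E,\qquad G(2m/|E|)\le e_1 .
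\end{equation}
By Lemma \ref{decay} and \eqref{interp}, there is a set $S=\{r_1\le r\le R_1,\ |z|\le R_1\}$ containing $E$, with $r_1>0$, such that
\begin{equation}\label{edge}
B\rho+\Phi+J\le e_1/2\quad\text{on }\partial S\text{ for all }\rho\in\mathcal C .
\end{equation}

Let $\alpha=\min\{1/2,1/(\gamma-1)\}$. Our unknowns are $\rho\in\mathcal C$ and a triple $\zeta$ of functions even in $z$. All of them vanish outside $S$, and
\begin{equation}\label{set5}
\|\rho\|_{C^\alpha(\Pi)}\le L_1,\qquad\|\zeta\|_{C^\alpha(\Pi)}\le1,
\end{equation}
with $L_1$ to be chosen. They form a convex set, compact in the uniform norm. They define the source
\[
s=(0,\eps\rho,0)+\eps^{5/4}\zeta .
\]
Take $D$ and the cutoffs symmetric about $z=0$. By uniqueness in Lemma \ref{solve}, the metric functions are even in $z$. By Lemma \ref{limit},
\begin{equation}\label{H5}
H:=\cH/\eps=B\rho+\Phi+J+o(1)\quad\text{in }C^2(S).
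\end{equation}
Define $\rho'$ on $S$, and the number $\lambda$, by
\begin{equation}\label{new}
\log\big(1+\eps G(\rho')\big)=\eps(H+\lambda)_+,\qquad\int_S\rho'\,\frac{A^2e^uW}{r\sqrt{1-v^2}}\,d\x=m .
\end{equation}
The integral is the rest mass divided by $\eps$. As a function of $\lambda$ it is continuous, unbounded, and strictly increasing once positive. So $\lambda$ is unique and depends continuously on $(\rho,\zeta)$. The weight in the integral is $1+O(\eps)$, so $\int\rho'\,d\x\le2m$.

The next lemma adapts Wu's bounds on the multiplier and the support \cite[Section 5]{Wu}.

\begin{lemma}\label{mult}
For small $\eps$ we have $\lambda\le-e_1$ and $\rho'\le L$, and $\rho'$ vanishes near $\partial S$.
\end{lemma}

\begin{proof}
At some point of $E$ we have $\rho'\le2m/|E|$. At that point \eqref{new} and \eqref{E} give $H+\lambda\le G(\rho')\le e_1$. On the other hand $H\ge3e_1-o(1)$ there, by \eqref{H5}. Hence $\lambda\le-e_1$. Now \eqref{edge} gives $H+\lambda<0$ on $\partial S$, and \eqref{L} gives $G(\rho')<G(L)$.
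\end{proof}

The pull of the hole also protects the monotonicity in $z$ against the relativistic corrections.

\begin{lemma}\label{mono}
For suitable $L_1$ and small $\eps$, we have $\rho'\in\mathcal C$ and $\|\rho'\|_{C^\alpha}\le L_1$.
\end{lemma}

\begin{proof}
Let $z\ge0$. Then $\partial_zB\rho\le0$, since a convolution of even functions of $z$ that are nonincreasing in $|z|$ is again such a function. Also $\partial_z\Phi\le-cz$ on $S$. The error in \eqref{H5} is even and small in $C^2$, so its $z$ derivative is $o(1)z$. Thus $\partial_zH\le0$, and $\rho'\in\mathcal C$ by Lemma \ref{mult}.

The $C^1(S)$ norm of $B\rho+\Phi+J$ is bounded on $\mathcal C$ by some $C_1$ independent of $L_1$. For small $\eps$, depending on $L_1$, we get $\|H\|_{C^1}\le C_1+1$. Since $G^{-1}$ is locally $C^\alpha$ and $\rho'\le L$, this bounds $\|\rho'\|_{C^\alpha}$ by a constant independent of $L_1$. We take $L_1$ to be that constant.
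\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put $p=\eps^2\rho'^\gamma$ and $\mu=\eps\rho'+p/(\gamma-1)$, with $v$ given by \eqref{constl}. By \eqref{new} these satisfy \eqref{euler}. Since $v=O(\sqrt\eps)$, their source is
\[
s'=(0,\eps\rho',0)+\eps^{5/4}\zeta',\qquad\|\zeta'\|_{C^\alpha}=O(\eps^{1/4}).
\]
So for small $\eps$ the continuous map $(\rho,\zeta)\mapsto(\rho',\zeta')$ preserves the set \eqref{set5}, and it has a fixed point. Proposition \ref{fixed} gives a regular solution.

Finally, multiply all lengths by $1/\eps$. The hole then has Kerr parameters $(M,a)$, the rest mass is $m$, and $l=\ell/\sqrt\eps$. The rest mass density and the pressure become $\eps^3\rho$ and $\eps^4\rho^\gamma$. So $K=\eps^{4-3\gamma}$, which takes all large values.
\end{proof}

\section{Existence for Several Black Holes}\label{s6}

Let $\delta>0$ be small, and put
\[
\ell=\delta^4,\qquad z_i=i\delta,\qquad S=\{r\ge\ell/4,\ |\x|\le4\}.
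\]
We use regime (N) with the pairs $(\ell^2M_i,\ell^2a_i)$, so that now $\Phi_i=\ell^2M_i/|\x-\x_i|$. We fix $\delta$ first and then let $\eps\to0$. In this section $c$, $C$ and $O(\cdot)$ are independent of both parameters. The symbol $o(1)$ means a quantity that tends to zero uniformly as $\eps\to0$ with $\delta$ fixed.

The fluid will be close to the Lane-Emden star
\[
\rho_0=\frac1{4\pi}(U_0-1)_+,\qquad U_0=B\rho_0=\begin{cases}1+\sin|\x|/|\x|,&|\x|\le\pi,\\ \pi/|\x|,&|\x|\ge\pi.\end{cases}
\]
Let $\mathcal X$ be the space of axisymmetric $L^4$ functions on $\{|\x|\le4\}$, and let
\[
\mathcal L\xi=\xi-\frac1{4\pi}\mathbf 1_{\{|\x|<\pi\}}B\xi .
\]
Fix a smooth axisymmetric $\psi_0$, supported in $\{r>1,\ |\x|<3\}$, with $\int\psi_0\,\partial_zU_0\,d\x\neq0$.

\begin{lemma}\label{linear}
There are bounded linear maps $\mathcal R:\mathcal X\to\mathcal X$ and $\Lambda:\mathcal X\to\R$ such that $\mathcal L\mathcal Rf=f+\Lambda(f)\psi_0$.
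\end{lemma}

\begin{proof}
The operator $\mathcal L$ is Fredholm of index zero. Suppose $\mathcal L\xi=0$. The spherical harmonic component of $B\xi$ of degree $n$ is a multiple of the spherical Bessel function $j_n(|\x|)$ for $|\x|<\pi$, and of $|\x|^{-n-1}$ outside. If it is nonzero, matching first derivatives requires $j_{n-1}(\pi)=0$, where $j_{-1}(t)=\cos t/t$. This holds only for $n=1$. So the kernel is one-dimensional. The range is therefore the annihilator of $\partial_zU_0$, which solves the adjoint equation. It does not contain $\psi_0$.
\end{proof}

Next we describe the rings. Fix a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Fix a nonzero $b\in C_c^\infty(1/4,1/2)$ with $b\ge0$. For $1\le i\le N$ put
\begin{gather*}
E_i=\{\ell/2\le r\le2\ell,\ \ell\le z-z_i\le2\ell\},\qquad E_0=\{\ell/2\le r\le2\ell,\ 1/2\le z\le1\},\\
\rho_i=\frac{\chi'((z-z_i)/\ell)\;b(1-\ell^2/(2r^2))}{\ell\,|\partial_z\Phi_i|}.
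\end{gather*}
The function $\rho_i$ is supported in $E_i$, and it is $\ell^{-1}$ times a fixed function of $(\x-\x_i)/\ell$. Hence
\[
c_i=\partial_zB\rho_i(\x_i)
\]
is positive and independent of $\delta$.

Our unknowns are $\xi\in\mathcal X$, a function $\xi_1$ supported in $E_1\cup\dots\cup E_N$, numbers $t_1,\dots,t_N$, and functions $s_1,s_3$ supported in $S$. They are subject to
\begin{equation}\label{set6}
\begin{gathered}
\|\xi\|_4\le\delta^{7/4},\qquad|\xi|\le1,\qquad|\xi_1|\le\delta^{3/2}/\ell,\\
0\le t_i\le N\delta/c_i,\qquad|s_1|,|s_3|\le\eps^{5/4}.
\end{gathered}
\end{equation}
This set is convex and weak-$*$ compact. We complete the source by
\[
s_2=\eps\sigma,\qquad\sigma=\mathbf 1_S(\rho_0+\xi)+\sum t_i\rho_i+\xi_1,
\]
and we let $U=B\sigma+\sum\Phi_i$.

\begin{lemma}\label{pot}
We have $U=U_0+B\xi+O(\delta^2)$ on $S$, and $B\xi=O(\delta^{7/4})$. Moreover
\begin{gather*}
\nabla U=\nabla\Phi_i+O(\delta)\ \text{ on }E_i\ (i\ge1),\qquad\nabla U=\nabla U_0+O(\delta)\ \text{ for }|\x|\ge1/2,\\
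\partial_z(U-\Phi_i)(\x_i)=-z_i/3+c_it_i+O(\delta^{3/2}).
\end{gather*}
\end{lemma}

\begin{proof}
The operator $B$ is bounded from $\mathcal X$ to $C^1(\R^3)$. The part of $\rho_0+\xi$ outside $S$ has $L^4$ norm $O(\ell^{1/2})=O(\delta^2)$. A density of size $\vartheta/\ell$ on $E_j$, $j\geq1$, has potential $O(\vartheta\ell)$ and field $O(\vartheta\ell^2(\ell+|\x-\x_j|)^{-2})$. On $S$ we have $\Phi_j=O(\ell)$. Near $\x_i$ we have $\nabla\Phi_j=O(\ell^2/\delta^2)$ for $j\ne i$. Finally, $\nabla U_0=-\x/3+O(|\x|^3)$. Adding these contributions gives each claim.
\end{proof}

Let $\cH$ and $v_l$ be given by \eqref{constl} with $l=\sqrt\eps\,\ell$, for the metric determined by $s$. By Lemma \ref{limit},
\begin{equation}\label{H6}
H:=\cH/\eps-1=U-1-\frac{\ell^2}{2r^2}+o(1)\quad\text{in }C^1(S).
\end{equation}
We prescribe the pressure on $S$ as $p=\eps^2\hat p$, where
\begin{equation}\label{press}
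\begin{gathered}
\hat p=\frac{H_+^2}{8\pi}-q(z)\,b(H)\,\mathbf 1_{\{r\le2\ell\}},\\
q(z)=\chi(3-2z)\sum t_i\,\chi\Big(\frac{z-z_i}{\ell}\Big).
\end{gathered}
\end{equation}
The second term lowers the pressure in columns that start at the rings and end in $E_0$. Note that $q=O(\delta)$ and that $q$ is supported in $0\le z\le1$.

By Lemma \ref{pot}, $H<0$ where $r\le\ell/2$ or $|\x|=4$. Where $r=2\ell$ and $0\le z\le1$, we have $H\ge\sin1-1/8-O(\delta)>1/2$. So $\hat p$ vanishes near $\partial S$, and the indicator function in \eqref{press} creates no discontinuity.

\begin{lemma}\label{matter}
For small $\delta$ and then small $\eps$, there are H\"older continuous $\mu$ and $v$, depending continuously on the unknowns, such that \eqref{euler} holds, $\mu=0$ where $H\le0$, and $0\le p\le C\eps\mu$. Their source satisfies $|s_1'|,|s_3'|\le\eps^{5/4}$ and $s_2'=\eps(\rho'+\rho'')$, where $\rho''$ is supported in $E_1\cup\dots\cup E_N$ and
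\[
\Big|\rho''-\sum t_i\rho_i\Big|\le\frac{C\delta^2}{\ell},\qquad\Big|\rho'-\frac{H_+}{4\pi}\Big|\le C\delta\,\mathbf 1_{\{r\le2\ell\}}+o(1).
\]
\end{lemma}

\begin{proof}
We have $d\hat p=n\,dH-q'b(H)\mathbf 1_{\{r\le2\ell\}}\,dz$, where
\[
n=\frac{H_+}{4\pi}-q\,b'(H)\,\mathbf 1_{\{r\le2\ell\}}\ge\frac{H_+}{8\pi}.
\]
Where the $dz$ term vanishes, \eqref{euler} is solved by $\mu+p=\eps n$ and $v=v_l$. That term is supported in the compact set
\[
E=(E_0\cup\dots\cup E_N)\cap\{1/4\le H\le1/2\},
\]
and it vanishes on the boundary of $E$.

On $E$ write $\mu+p=\eps\varrho$ and $v=\sqrt\eps\,V$. At each point, \eqref{euler} is a pair of equations for $(\varrho,V)$. By Lemma \ref{limit} and $\nabla\omega/\sqrt\eps=o(1)$, this pair differs by $o(1)$, locally in $C^1$ with respect to $(\varrho,V)$, from
\[
n\Big(dU+\frac{\ell^2}{r^3}\,dr\Big)-q'b(H)\,dz=\varrho\Big(dU+\frac{V^2}{r}\,dr\Big).
\]
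By Lemma \ref{pot}, $U_z\le-c$ and $|U_r|\le C$ on $E$. On $E_i$ with $i\ge1$, this holds because the field of the $i$th hole dominates that of its ring. So the limiting equations give
\[
\varrho=n-\frac{q'b(H)}{U_z},\qquad\frac{\varrho V^2}{r}=\frac{n\ell^2}{r^3}+q'b(H)\frac{U_r}{U_z}.
\]
On $E$ we have $n\ge c$. On $E_i$ with $i\ge1$ we have $0\le q'\le C\delta/\ell$, and on $E_0$ we have $|q'|\le C\delta$. Hence $\varrho\ge c$ and $\varrho V^2/r\ge c/\ell$.

The root with $V>0$ is therefore nondegenerate, uniformly for fixed $\delta$. The implicit function theorem gives a unique solution of the exact equations within $o(1)$ of it. This solution depends smoothly on the coefficients. By uniqueness it agrees with the previous one wherever $q'b(H)=0$.

The inequality $0\le p\le C\eps\mu$ follows from \eqref{press} and the lower bounds on $n$ and $\varrho$. For fixed $\delta$, $s_1'$ is of order $\eps^2$, $s_3'$ is of order $\eps^{3/2}$, and $s_2'/\eps=(\mu+p)/\eps+o(1)$. Let $\rho''=-q'b(H)/U_z$ on $E_1\cup\dots\cup E_N$, and let $\rho'=s_2'/\eps-\rho''$. On $E_i$, Lemma \ref{pot} gives $H=1-\ell^2/(2r^2)+O(\delta)$ and $U_z=\partial_z\Phi_i+O(\delta)$. Both estimates follow.
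\end{proof}

Extend $\rho'$ by zero outside $S$, and put
\[
f=\rho'-\rho_0-\frac1{4\pi}\mathbf 1_{\{|\x|<\pi\}}B\xi .
\]
We map the unknowns to
\begin{equation}\label{map}
\xi'=\mathcal Rf,\qquad\xi_1'=\rho''-\sum t_i\rho_i,\qquad t_i'=t_i+\frac{F_i}{4\eps^2\ell^2M_ic_i},\qquad s_1',\qquad s_3' .
\end{equation}

\begin{lemma}\label{inv}
For small $\delta$ and then small $\eps$, the map \eqref{map} is continuous and preserves the set \eqref{set6}.
\end{lemma}

\begin{proof}
Continuity follows from Section \ref{s3} and Lemma \ref{matter}. That lemma also gives the bounds on $\xi_1'$, $s_1'$ and $s_3'$. By Lemmas \ref{limit} and \ref{pot},
\[
t_i'=\frac{i\delta}{3c_i}+O(\delta^{3/2})+o(1),
\]
which lies in $[0,N\delta/c_i]$.

It remains to estimate $f$. By \eqref{H6} and Lemmas \ref{pot} and \ref{matter},
\[
\Big|\rho'-\frac1{4\pi}(U_0-1+B\xi)_+\Big|\le C\min\{1,\ell^2/r^2\}+C\delta^2+o(1).
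\]
For small $\eps$ the right side has $L^4$ norm $O(\delta^2)$. Next,
\[
(U_0-1+B\xi)_+-(U_0-1)_+-\mathbf 1_{\{|\x|<\pi\}}B\xi
\]
is bounded by $|B\xi|$ and vanishes where $|U_0-1|>|B\xi|$. As $\nabla U_0\ne0$ on $|\x|=\pi$, its $L^4$ norm is $O(\|B\xi\|_\infty^{5/4})=O(\delta^{35/16})$. Hence $\|\xi'\|_4\le C\|f\|_4\le C\delta^2\le\delta^{7/4}$.

Finally, $\rho'$ and $\rho_0$ both lie between $0$ and $1/(4\pi)$, up to $O(\delta)$. So $|f|\le1/(4\pi)+O(\delta)$. The equation $\mathcal L\xi'=f+\Lambda(f)\psi_0$ then gives $|\xi'|\le|f|+C\delta^2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Lemma \ref{inv}, the map \eqref{map} has a fixed point. There $F_i=0$ for all $i$. By Lemma \ref{linear}, $\rho_0+\xi=\rho'+\Lambda\psi_0$ with $\Lambda=\Lambda(f)$. Therefore
\[
s=s'+(0,\eps\Lambda\psi_0,0).
\]
We show that $\Lambda=0$. By \eqref{stokes}, $\|dk-\eta\|_2$ is at most $\eps^2|\Lambda|$ times a constant depending on $\delta$. Integrating \eqref{bianchi} and using $|s_1|\le\eps^{5/4}$, we get
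\[
0=-\sum F_i=\int_\Pi d\eta=-4\eps^2\Lambda\Big(\int\psi_0\,U_z\,d\x+o(1)\Big).
\]
By Lemma \ref{pot} and the choice of $\psi_0$, the last integral is bounded away from zero. So $\Lambda=0$.

Proposition \ref{fixed} now gives a regular solution with $N$ black holes. Multiply all lengths by $(\eps\ell^2)^{-1}$. The holes then have angular momenta $M_ia_i$ and areas $\cA(M_i,a_i)(1+o(1))$. The inequality $0\le p\le C\eps\mu$ is unchanged. Taking $\eps$ small completes the proof.
\end{proof}

\end{document}
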